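# The reduction of the unitary dual to unitarily small $K$-types

Claude

*Autonomous unpublished manuscript*

### Table of Contents

Introduction
1. Projections on the dominant chamber
2. Lowest $K$-types and cohomological induction
3. The Casimir inequality
4. The reduction to $G(\lambda_u)$
5. Unitarily small $K$-types

References

### Introduction

Let $G$ be a real reductive group in Harish-Chandra's class. Salamanca-Riba and Vogan [10] cut the unitary dual of $G$ into pieces $\Pi_u^{\lambda_u}(G)$ according to lowest $K$-types, and attach to each piece a Levi subgroup $G(\lambda_u)$. Their main theorem ([10, Th. 5.8]) identifies each piece with the corresponding piece for $G(\lambda_u)$, and locates its infinitesimal characters. It is proved there assuming a conjecture about signatures of Hermitian forms ([10, Conj. 5.7]). We give a shorter proof that does not need this assumption. The new step is to take the real part of one eigenvalue of the Casimir operator.

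The idea can be seen for $G=\mathrm{SL}(2,\mathbb R)$. Let $X$ be irreducible and unitary, with infinitesimal character $\phi$ and $\operatorname{Re}\phi>1$. Then $X\otimes\mathbb C^2$ has an irreducible submodule $X'$ of infinitesimal character $\phi-1$. The cross term of the Casimir operator of $X\otimes\mathbb C^2$ acts on $X'$ by $-(\phi+1)$. Its Hermitian part involves only $\mathfrak k$, and on the $\mathrm{SO}(2)$-type $n$ the eigenvalues of that part are among $n-1$ and $-n-1$. So every $\mathrm{SO}(2)$-type $n$ of $X'$ has $|n|\ge\operatorname{Re}\phi>1$. Hence $X'$ is a discrete series representation, and so is its translate $X$.

We now fix notation, mostly that of [10]. Let $\theta$ be a Cartan involution with fixed group $K$, and write $\mathfrak g_0=\mathfrak k_0+\mathfrak p_0$. Fix a $G$-invariant, $\theta$-invariant form $\langle\ ,\ \rangle$, negative on $\mathfrak k_0$ and positive on $\mathfrak p_0$. Let $T^c$ be a maximal torus of $K$ and $\mathfrak h^c=\mathfrak t^c+\mathfrak a^c$ its centralizer in $\mathfrak g$. Put

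$$
E=i(\mathfrak t_0^c)^*+(\mathfrak a_0^c)^*,\qquad V=E^\theta=i(\mathfrak t^c_0)^*. \tag{0.1}
$$

The Euclidean space $E$ contains the root system $\Delta=\Delta(\mathfrak g,\mathfrak h^c)$, with Weyl group $W$. The canonical real part $\mathrm{RE}\,\phi$ of $\phi\in(\mathfrak h^c)^*=E+iE$ is its component in $E$. No root vanishes on $\mathfrak t^c$, so each element of $V$ is dominant for some $\theta$-stable positive system.

For $z\in V$, let $G(z)$ be the stabilizer of $z$ in $G$. Let $\mathfrak q(z)=\mathfrak g(z)+\mathfrak u(z)$ be the parabolic subalgebra given by the roots that are nonnegative on $z$, and $\rho(\mathfrak u(z))$ half the sum of the roots of $\mathfrak u(z)$. The group $G(z)$ is in Harish-Chandra's class, so it fixes the center of $\mathfrak g(z)$. Write $\mathcal L_z$ for cohomological induction from $\mathfrak q(z)$ in degree $S=\dim(\mathfrak u(z)\cap\mathfrak k)$, and $\mathcal L_z^K$ for its analogue from $G(z)\cap K$ to $K$ ([6, Ch. V]).

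Given $y\in E$, choose a positive system making $y$ dominant. Let $\rho$ be its half sum and $P$ the nearest-point projection on its closed chamber, and set

$$
T_\rho(y)=P(y-\rho). \tag{0.2}
$$

Fix $\Delta^+(\mathfrak k,\mathfrak t^c)$, with sum $2\rho_c$. A lowest $K$-type of a module is one whose highest weights $\mu$ minimize $|\mu+2\rho_c|$. For any highest weight $\mu$, use a $\theta$-stable positive system making $\mu+2\rho_c$ dominant to define

$$
\lambda_a(\mu)=P(\mu+2\rho_c-\rho),\qquad \lambda_u(\mu)=P(\mu+2\rho_c-2\rho). \tag{0.3}
$$

Section 1 shows that the choices do not matter. Let $\Lambda_u$ be the set of all $\lambda_u(\mu)$. For $\lambda_u\in\Lambda_u$, let $B_u^{\lambda_u}(G)$ be the set of $K$-types having a highest weight $\mu$ with $\lambda_u(\mu)=\lambda_u$. Let $\Pi_u^{\lambda_u}(G)$ be the set of irreducible unitary $(\mathfrak g,K)$-modules with a lowest $K$-type in $B_u^{\lambda_u}(G)$.

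THEOREM 0.1. *Suppose $\lambda_u\in\Lambda_u$. Put $L=G(\lambda_u)$ and $\mathfrak u=\mathfrak u(\lambda_u)$, and let $W_L$ and $\rho_L$ be the Weyl group and a half sum of positive roots for $\mathfrak l$.*

a) *The functor $\mathcal L_{\lambda_u}$ gives a bijection from $\Pi_u^{\lambda_u}(L)$ onto $\Pi_u^{\lambda_u}(G)$.*

b) *Let $Z$ be an irreducible unitary $(\mathfrak l,L\cap K)$-module of infinitesimal character $\phi(Z)$, containing some $L\cap K$-type in $B_u^{\lambda_u}(L)$. Then $\mathrm{RE}\,\phi(Z)\in\lambda_u+\operatorname{conv}(W_L\rho_L)$.*

c) *Let $X\in\Pi_u^{\lambda_u}(G)$ have infinitesimal character $\phi(X)$, with $\mathrm{RE}\,\phi(X)$ dominant for the roots of $\mathfrak u$. Then $\mathrm{RE}\,\phi(X)\in\lambda_u+\rho(\mathfrak u)+\operatorname{conv}(W_L\rho_L)$, and $T_\rho(\mathrm{RE}\,\phi(X))=\lambda_u$.*

This is the full conclusion of [10, Th. 5.8], and part (a) is Conjecture 0.6 of [10]. (Any other $\theta$-stable Cartan subalgebra of $\mathfrak l$ may replace $\mathfrak h^c$, since inner automorphisms of $\mathfrak l$ preserve all the assertions.) We neither use nor prove Conjecture 5.7 of [10]; part (b) is what that conjecture says about unitary modules.

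The theorem comes from the following inequality, proved in Section 3. We write $\varpi_\alpha$ for the fundamental weights, taken in the span of $\Delta$, and $y^+$ for the dominant $W$-conjugate of $y$.

PROPOSITION 0.2. *Fix a $\theta$-stable positive system. Let $X$ be irreducible and unitary, with infinitesimal character $\phi$ chosen so that $\Phi=\mathrm{RE}\,\phi$ is dominant. Let $I$ be a $\theta$-stable set of simple roots with $\langle\Phi,\alpha^\vee\rangle>1$ for $\alpha\in I$, and put $\varpi=\sum_{\alpha\in I}\varpi_\alpha$. Then every highest weight $\mu$ of a $K$-type of $X$ satisfies*

$$
\langle(\mu+2\rho_c)^+-\rho,\varpi\rangle\ \ge\ \langle\Phi,\varpi\rangle .
$$

Like [10], we quote Vogan's classification by lowest $K$-types and the basic theory of cohomological induction. We also quote the translation principle. We do not need the signature computations on the bottom layer, the expansion of signatures in tempered characters, or the comparison with real parabolic induction, all of which enter the proof in [10].

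Conjecture 5.7 of [10] was proved for $\mathrm U(p,q)$ by Wong [14]. The closest general result is the FPP theorem of Davis and Mason-Brown [4], proved with mixed Hodge modules; for special cases see [5], [8], and [14]. From [4] we take the idea of translating by $-\varpi$, and the comparison of lengths used in Section 3. The Casimir operator replaces the Hodge filtration, and the FPP theorem falls out of our argument (Remark 4.2). Pairing a unitary module with a finite-dimensional one carrying the inner product of the compact form is familiar from Kuga's lemma ([2, Ch. II]). The model for inequalities of this kind is Parthasarathy's [9]. Section 1 and Lemma 2.3 rework ideas of [3] and [10].

Section 5 is independent of Sections 2–4. It gives a short proof of the other principal result of [10], the description of the unitarily small $K$-types ([10, Th. 6.7]).

## 1. Projections on the dominant chamber

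Fix a positive system. Write $x\preceq y$ if $y-x$ is a nonnegative combination of simple roots. For dominant $b$, write $x\preceq_b y$ if moreover $\langle y-x,b\rangle=0$; this means that only simple roots orthogonal to $b$ occur. The stabilizer $W_b$ is generated by the reflections in those simple roots. We use two standard facts about dominant $a$ and $b$: $wb\preceq b$ for all $w\in W$; and $a\in\operatorname{conv}(Wb)$ if and only if $a\preceq b$ ([7, §3]).

LEMMA 1.1. *Let $a$ and $b$ be dominant.*

a) *If $x\preceq_b y$, then $\langle x,\alpha\rangle\ge\langle y,\alpha\rangle$ for each simple $\alpha$ with $\langle b,\alpha\rangle>0$.*

b) *If $\langle wa,b\rangle=\langle a,b\rangle$, then $wa\in W_b\,a$.*

c) *$P(y)$ is the unique dominant $p$ with $y\preceq_p p$.*

*Proof.* Part (a) holds because distinct simple roots have nonpositive inner product. For (b), move $wa$ by $W_b$ to an element $a'$ dominant for the simple roots orthogonal to $b$. Then $a'\preceq_b a$, so $a'$ is dominant by (a), and $a'=a$. Part (c) is the usual characterization of the nearest point $p$ of a closed convex cone: $p-y$ lies in the dual cone and is orthogonal to $p$. $\square$

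By (a) and (c), for $y$ dominant and $\alpha$ simple,

$$
\langle P(y-\rho),\alpha\rangle>0\ \Longrightarrow\ \langle y,\alpha^\vee\rangle>1. \tag{1.1}
$$

In particular $W_y$ fixes $P(y-\rho)$. So $T_\rho$ is well defined and commutes with $W$ and $\theta$. It therefore preserves $V$, where it agrees with the map of [10], and $\mathfrak q(y)\subset\mathfrak q(T_\rho(y))$ for $y\in V$.

Let $y$ be dominant, $x=T_\rho(y)$, and $p=T_\rho(x)$. Simple roots orthogonal to $x$ are orthogonal to $p$, so $y-2\rho\preceq_p x-\rho\preceq_p p$. Thus $P(y-2\rho)=p$, and

$$
\lambda_a(\mu)=T_\rho(\mu+2\rho_c),\qquad\lambda_u(\mu)=T_\rho(\lambda_a(\mu)). \tag{1.2}
$$

LEMMA 1.2. *Suppose $p\in V$. Put $L=G(p)$ and $\mathfrak u=\mathfrak u(p)$, and let $T^L_\rho$ be the map (0.2) for $L$. Then*

$$
(T_\rho^L)^{-1}(p)=p+\operatorname{conv}(W_L\rho_L),\qquad T_\rho^{-1}(p)=(T_\rho^L)^{-1}(p)+\rho(\mathfrak u).
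$$

*Every element of $T_\rho^{-1}(p)$ is strictly positive on the roots of $\mathfrak u$.*

*Proof.* Make $p$ dominant, so that $\rho=\rho_L+\rho(\mathfrak u)$ and $W_L=W_p$. Put $R=p+\operatorname{conv}(W_L\rho)$. Since $W_L$ permutes the roots of $\mathfrak u$, they are strictly positive on $R$. Hence $R$ is the $W_L$-saturation of its dominant part. By equivariance of $T_\rho$, the same is true of $T_\rho^{-1}(p)$. For dominant $y$,

$$
T_\rho(y)=p\iff y-p\preceq_p\rho\iff y-p\in\operatorname{conv}(W_L\rho).
$$

So $T_\rho^{-1}(p)=R$. Applying this to $L$ as well as to $G$ gives both formulas. $\square$

## 2. Lowest $K$-types and cohomological induction

We begin with the results to be quoted.

PROPOSITION 2.1. *Suppose $z\in V$, $L=G(z)$, and $\mathfrak u=\mathfrak u(z)$. Let $Z$ be an $(\mathfrak l,L\cap K)$-module of finite length with infinitesimal character $\psi-\rho(\mathfrak u)$.*

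a) *$\mathcal L_z(Z)$ has finite length and infinitesimal character $\psi$. It contains $\mathcal L_z^K(Z)$ as a $K$-module.*

b) *Each $K$-type of $\mathcal L_z(Z)$ has a $T^c$-weight in common with $Z\otimes\bigwedge^{\mathrm{top}}(\mathfrak u\cap\mathfrak p)\otimes S(\mathfrak u\cap\mathfrak p)$.*

c) *If $x\in V$ and $\mathfrak q(x)\subset\mathfrak q(z)$, then $\mathcal L_x\simeq\mathcal L_z\circ\mathcal L'$, where $\mathcal L'$ is induction to $L$ from $\mathfrak q(x)\cap\mathfrak l$. The same holds for the compact functors.*

d) *Let $F$ be a finite-dimensional $(\mathfrak g,K)$-module. Each composition factor of $\mathcal L_z(Z)\otimes F$ occurs in $\mathcal L_z(Z_1)$ for some composition factor $Z_1$ of $Z\otimes F$. The infinitesimal character of $Z_1$ is $\psi+\gamma-\rho(\mathfrak u)$ for some weight $\gamma$ of $F$.*

e) *Assume $\mathrm{RE}\,\psi$ is strictly positive on the roots of $\mathfrak u$. Then $\mathcal L_z$ is exact on such modules $Z$. If $Z$ is irreducible, then $\mathcal L_z(Z)$ is irreducible, and it is unitary if and only if $Z$ is.*

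For (a) and (b) see [6, Cor. 5.25, Ths. 5.35 and 5.80]. Part (c) is the top corner of the spectral sequence in [6, Th. 11.77]. Part (d) combines the Mackey isomorphisms ([6, Th. 2.103]), the long exact sequences for a filtration of $F$ by the opposite parabolic, and Kostant's theorem ([6, Th. 7.133]). Part (e) is [13, Ths. 1.2 and 1.3]; see also [6, Th. 0.50].

For $x\in V$, let $\Pi^x(G)$ be the (possibly empty) set of irreducible $(\mathfrak g,K)$-modules having a lowest $K$-type with a highest weight $\mu$ such that $\lambda_a(\mu)\in W(K,T^c)\,x$. Put

$$
\mathcal Y(x)=\Pi^{x-\rho(\mathfrak u(x))}(G(x)).
$$

THEOREM 2.2 (Vogan [11], [12, Lemma 6.5.4, Ths. 6.5.9 and 6.5.12]; see [3] for the formula (0.3), and [6, Chs. X–XI]). *The sets $\Pi^x(G)$ attached to distinct $W(K,T^c)$-orbits are disjoint. Suppose $Y\in\mathcal Y(x)$ and $\eta$ is a lowest $G(x)\cap K$-type of $Y$. Then $\mathcal L_x^K(\eta)$ is irreducible, and exactly one composition factor $J(Y)$ of $\mathcal L_x(Y)$ contains it. This factor does not depend on $\eta$, and $J$ is a bijection from $\mathcal Y(x)$ onto $\Pi^x(G)$.*

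Given $Y\in\mathcal Y(x)$, we always write its infinitesimal character as $\psi-\rho(\mathfrak u(x))$, so that $J(Y)$ has infinitesimal character $\psi$. Then

$$
\langle\psi,z\rangle=\langle x,z\rangle\qquad\text{for all } z\in V \text{ central in }\mathfrak g(x). \tag{2.1}
$$

Indeed $z$ acts on $Y$ by the scalar $\langle\psi-\rho(\mathfrak u(x)),z\rangle$. This scalar can also be read from a highest weight of $\eta$, which differs from $x-\rho(\mathfrak u(x))$ by a combination of restricted roots of $\mathfrak g(x)$.

Suppose now that $z\in V$ and $\mathfrak q(x)\subset\mathfrak q(z)$, and put $L=G(z)$. The stabilizer in $L$ of $x-\rho(\mathfrak u(z))$ is $G(x)$, and $\rho(\mathfrak u(x))=\rho(\mathfrak u(z))+\rho(\mathfrak u(x)\cap\mathfrak l)$. So Theorem 2.2 for $L$ gives a second bijection on the same set,

$$
J_L\colon\mathcal Y(x)\to\Pi^{x-\rho(\mathfrak u(z))}(L).
$$

The module $J_L(Y)$ has infinitesimal character $\psi-\rho(\mathfrak u(z))$.

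LEMMA 2.3. *In this setting, assume $\mathrm{RE}\,\psi$ is strictly positive on the roots of $\mathfrak u(z)$. Then $J(Y)=\mathcal L_z(J_L(Y))$, and $J(Y)$ is unitary if and only if $J_L(Y)$ is.*

*Proof.* By Proposition 2.1(c) and (e), $\mathcal L_z(J_L(Y))$ is an irreducible subquotient of $\mathcal L_x(Y)$. By (a) and (c) it contains $\mathcal L^K_x(\eta)$, so it is $J(Y)$. The last claim is (e). $\square$

LEMMA 2.4. *Let $\mu$ be a highest weight of a lowest $K$-type of an irreducible module $X$. Put $x=\lambda_a(\mu)$, and write $X=J(Y)$ with $Y\in\mathcal Y(x)$. Use a $\theta$-stable positive system making $\mu+2\rho_c$ dominant. Suppose that $\Phi=(\mathrm{RE}\,\psi)^+$ lies in $V$. Let $\varpi\in V$ be dominant, with $\langle\Phi,\alpha\rangle>0$ for each simple $\alpha$ not orthogonal to $\varpi$, and assume*

$$
\langle\mu+2\rho_c-\rho,\varpi\rangle\ge\langle\Phi,\varpi\rangle. \tag{2.2}
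$$

*Then $x\preceq_\varpi\Phi$, $\ \mathfrak q(x)\subset\mathfrak q(\varpi)$, and $\mathrm{RE}\,\psi\in W_\varpi\Phi$.*

*Proof.* Average $\mathrm{RE}\,\psi$ over $W_x$, and then over $\{1,\theta\}$. This projects it orthogonally on the elements of $V$ central in $\mathfrak g(x)$, so the result is $x$, by (2.1). Since $\theta\Phi=\Phi$, we get $x\preceq\Phi$. By Lemma 1.1(c),

$$
\mu+2\rho_c-\rho\preceq x\preceq\Phi.
$$

Now (2.2) forces $x\preceq_\varpi\Phi$. By Lemma 1.1(a), $x$ is positive on each simple root not orthogonal to $\varpi$; that is, $\mathfrak q(x)\subset\mathfrak q(\varpi)$. So $\varpi$ is central in $\mathfrak g(x)$, and (2.1) gives $\langle\mathrm{RE}\,\psi,\varpi\rangle=\langle x,\varpi\rangle=\langle\Phi,\varpi\rangle$. Apply Lemma 1.1(b). $\square$

## 3. The Casimir inequality

A unitary module of infinitesimal character $\phi$ is its own Hermitian dual, and the infinitesimal character of that dual has real part $\theta\,\mathrm{RE}\,\phi$. So for any $\theta$-stable positive system,

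$$
(\mathrm{RE}\,\phi)^+\in V. \tag{3.1}
$$

*Proof of Proposition* 0.2. On the identity component of $G$, the module $X$ is a finite sum of irreducible unitary modules of infinitesimal character $\phi$. We may therefore take $G$ connected. After passing to a finite cover, we may assume that the irreducible $\mathfrak g$-module $F$ of highest weight $\varpi$ is a representation of $G$. Its weights $\gamma$ satisfy

$$
\gamma\preceq\varpi,\qquad|\gamma|\le|\varpi|. \tag{3.2}
$$

The weight $\Phi'=\Phi-\varpi\in V$ is dominant, and positive on $I$. The roots orthogonal to $\Phi'$ are exactly those orthogonal to $\Phi$, and they are orthogonal to $\varpi$. So $\phi$ and $\phi-\varpi$ have dominant real parts and the same stabilizer in $W$. For two such weights differing by an integral weight, the translation functor is an equivalence ([1, Th. 4.1]). In particular the summand of $X\otimes F^*$ with generalized infinitesimal character $\phi-\varpi$ is nonzero. Choose an irreducible submodule $X'$ of it. The inclusion $X'\to X\otimes F^*$ yields a nonzero, hence surjective, map

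$$
X'\otimes F\to X. \tag{3.3}
$$

Let $\mu'$ be the highest weight of a lowest $K$-type of $X'$. The proposition is unaffected if the positive system, $\phi$, and $I$ are all moved by an element of $W$ commuting with $\theta$. So we may assume that $\mu'+2\rho_c$ is dominant. We first prove the inequality for $X'$ and $\mu'$, and then carry it back to $X$.

LEMMA 3.1. *With this notation, $\langle\mu'+2\rho_c-\rho,\varpi\rangle\ge\langle\Phi',\varpi\rangle$.*

*Proof.* Choose orthogonal bases $\{e_i\}$ of $\mathfrak k_0$ and $\{f_j\}$ of $\mathfrak p_0$, with square lengths $-1$ and $1$. The Casimir operators are $\Omega_K=-\sum e_i^2$ and $\Omega_G=\Omega_K+\sum f_j^2$. On $X\otimes F^*$,

$$
\tfrac12(\Omega_G-\Omega_G\otimes1-1\otimes\Omega_G)=A+B,\qquad A=-\sum e_i\otimes e_i,\quad B=\sum f_j\otimes f_j.
$$

On the submodule $X'$ this operator is the scalar

$$
\tfrac12\bigl(\langle\phi-\varpi,\phi-\varpi\rangle-\langle\phi,\phi\rangle-\langle\varpi,\varpi+2\rho\rangle\bigr)=-\langle\phi+\rho,\varpi\rangle.
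$$

Give $X$ its invariant inner product, and give $F^*$ one invariant under $\mathfrak k_0+i\mathfrak p_0$. Each $e_i$ is skew-Hermitian on both factors. Each $f_j$ is skew-Hermitian on $X$ and Hermitian on $F^*$. So $A$ is Hermitian and $B$ is skew-Hermitian. For a unit vector $v\in X'$ of $K$-type $\mu'$, taking real parts gives

$$
(Av,v)=-\langle\Phi+\rho,\varpi\rangle. \tag{3.4}
$$

On the other hand $A=\frac12(\Omega_K-\Omega_K\otimes1-1\otimes\Omega_K)$. Put $c(\nu)=\langle\nu,\nu+2\rho_c\rangle$. Each eigenvalue of $A$ on the $\mu'$-isotypic part of $X\otimes F^*$ has the form $\frac12(c(\mu')-c(\delta)-c(\tau))$. Here $\delta$ and $\tau$ are highest weights of $K$-types of $X$ and $F$, and $\delta$ occurs in $\mu'\otimes\tau$. Therefore $c(\delta)\le c(\mu'+\tau)$, and the eigenvalue is at least

$$
-\langle\mu'+2\rho_c,\tau\rangle-|\tau|^2\ \ge\ -\langle\mu'+2\rho_c,\varpi\rangle-|\varpi|^2 .
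$$

The last step uses (3.2), since $\tau$ is the projection on $V$ of a weight of $F$. Comparison with (3.4) gives $\langle\Phi+\rho,\varpi\rangle\le\langle\mu'+2\rho_c,\varpi\rangle+|\varpi|^2$, which is the lemma. $\square$

We return to the proposition. Put $x=\lambda_a(\mu')$ and $\mathfrak u=\mathfrak u(x)$, and write $X'=J(Y)$. By Lemmas 3.1 and 2.4, $\mathfrak q(x)\subset\mathfrak q(\varpi)$ and $\mathrm{RE}\,\psi=w\Phi'$ with $w\in W_\varpi$.

By (3.3) and Proposition 2.1(d), $X$ is a composition factor of some $\mathcal L_x(Y_1)$, where $Y_1$ is irreducible of infinitesimal character $\psi+\gamma-\rho(\mathfrak u)$ and $\gamma$ is a weight of $F$. Hence $\psi+\gamma\in W\phi$, and

$$
|\Phi'+w^{-1}\gamma|=|\Phi'+\varpi|.
$$

Expanding the squares and applying (3.2) to $w^{-1}\gamma$, we find $w^{-1}\gamma\preceq_{\Phi'}\varpi$. Simple roots orthogonal to $\Phi'$ are orthogonal to $\varpi$, so $\langle\gamma,\varpi\rangle=|\varpi|^2$. Therefore $\langle\mathrm{RE}\,\psi+\gamma,\varpi\rangle=\langle\Phi,\varpi\rangle$.

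Since $\varpi$ is central in $\mathfrak g(x)$, every $T^c$-weight of $Y_1$ has inner product $\langle\Phi-\rho(\mathfrak u),\varpi\rangle$ with $\varpi$. Also $\varpi$ is nonnegative on the weights of $\mathfrak u\cap\mathfrak p$ and on $\Delta^+(\mathfrak k,\mathfrak t^c)$. By Proposition 2.1(b), each highest weight $\mu$ of $X$ satisfies

$$
\langle\mu,\varpi\rangle\ge\langle\Phi-\rho(\mathfrak u)+2\rho(\mathfrak u\cap\mathfrak p),\varpi\rangle .
$$

Add $\langle2\rho_c,\varpi\rangle=\langle2\rho(\mathfrak u\cap\mathfrak k),\varpi\rangle$, and use $\langle\rho(\mathfrak u),\varpi\rangle=\langle\rho,\varpi\rangle$. The result is $\langle\mu+2\rho_c,\varpi\rangle\ge\langle\Phi+\rho,\varpi\rangle$. Replacing $\mu+2\rho_c$ by its dominant conjugate can only increase the left side. $\square$

## 4. The reduction to $G(\lambda_u)$

PROPOSITION 4.1. *Suppose $Y\in\mathcal Y(x)$ and $J(Y)$ is unitary. Then $T_\rho(\mathrm{RE}\,\psi)=T_\rho(x)$.*

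*Proof.* After conjugating by $N_K(T^c)$, we may take $x=\lambda_a(\mu)$ and choose the positive system as in Lemma 2.4. Let $I$ consist of all simple roots with $\langle\Phi,\alpha^\vee\rangle>1$; it is $\theta$-stable by (3.1). Proposition 0.2 supplies (2.2), so $x\preceq_\varpi\Phi$ and $\mathrm{RE}\,\psi\in W_\varpi\Phi$.

Put $p=T_\rho(\Phi)$. By (1.1), the simple roots outside $I$ are orthogonal to $p$. Hence $x-\rho\preceq_p\Phi-\rho\preceq_p p$, which gives $T_\rho(x)=p$. Likewise $W_\varpi$ fixes $p$, which gives $T_\rho(\mathrm{RE}\,\psi)=p$. $\square$

*Remark* 4.2. In this proof $\mathfrak q(x)\subset\mathfrak q(\varpi)$, and $\mathrm{RE}\,\psi$ is strictly positive on the roots of $\mathfrak u(\varpi)$. By Lemma 2.3, $J(Y)$ is induced in the good range from a unitary module for $G(\varpi)$, a proper subgroup if $I\ne\emptyset$. This recovers the FPP theorem of [4].

*Proof of Theorem* 0.1. Let $x$ run over representatives for the orbits of $W(L\cap K,T^c)$ on $V\cap T_\rho^{-1}(\lambda_u)$. We claim that $\Pi_u^{\lambda_u}(G)$ and $\Pi_u^{\lambda_u}(L)$ are the sets of unitary members of the disjoint unions

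$$
\coprod_x\Pi^x(G)\qquad\text{and}\qquad\coprod_x\Pi^{x-\rho(\mathfrak u)}(L). \tag{4.1}
$$

By (1.2), a module lies in the first union exactly when some highest weight $\mu$ of a lowest $K$-type has $\lambda_u(\mu)\in W(K,T^c)\lambda_u$. Both $\lambda_u(\mu)$ and $\lambda_u$ are $K$-dominant, so they are then conjugate by an element preserving $\Delta^+(\mathfrak k,\mathfrak t^c)$. Such an element permutes the highest weights of each $K$-type, so we may arrange $\lambda_u(\mu)=\lambda_u$. The union is disjoint by Theorem 2.2, because the stabilizer of $\lambda_u$ in $W(K,T^c)$ is $W(L\cap K,T^c)$. The same reasoning applies to $L$, by Lemma 1.2. This proves the claim.

For each such $x$ we have $\mathfrak q(x)\subset\mathfrak q(\lambda_u)$, so $J$ and $J_L$ parametrize the two corresponding terms of (4.1) by $\mathcal Y(x)$. Suppose that either $J(Y)$ or $J_L(Y)$ is unitary. Proposition 4.1, for $G$ or for $L$, gives

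$$
T_\rho(\mathrm{RE}\,\psi)=\lambda_u\qquad\text{or}\qquad T_\rho^L(\mathrm{RE}\,\psi-\rho(\mathfrak u))=\lambda_u .
$$

By Lemma 1.2 these conditions are equivalent, and they make $\mathrm{RE}\,\psi$ strictly positive on the roots of $\mathfrak u$. By Lemma 2.3, both modules are unitary and $J(Y)=\mathcal L_{\lambda_u}(J_L(Y))$. This proves (a).

For (c), write $X=J(Y)$ as above, and use a positive system containing the roots of $\mathfrak u$. The weights $\mathrm{RE}\,\phi(X)$ and $\mathrm{RE}\,\psi$ are $W$-conjugate and dominant for $\mathfrak u$. Each is therefore $W_L$-conjugate to the dominant element of their common orbit. So $\mathrm{RE}\,\phi(X)\in T_\rho^{-1}(\lambda_u)$, and Lemma 1.2 gives (c).

For (b) we may assume $G=L$, so that $\lambda_u$ is central. Let $\mu$ be a highest weight of $Z$ with $\lambda_u(\mu)=\lambda_u$, and make $\mu+2\rho_c$ dominant. Put $\Phi=(\mathrm{RE}\,\phi(Z))^+$ and $p=T_\rho(\Phi)$, and let $I$ be the set of simple roots positive on $p$. By (1.1) and (3.1), Proposition 0.2 applies. With Lemma 1.1(c) it gives

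$$
\langle p,\varpi\rangle=\langle\Phi-\rho,\varpi\rangle\le\langle\mu+2\rho_c-2\rho,\varpi\rangle\le\langle\lambda_u,\varpi\rangle=0 .
$$

The left side is positive unless $I$ is empty, so $p$ is central. The weights $p$, $\Phi$, $\mu$, and $\lambda_u$ lie in $V$ and agree on the part of the center of $\mathfrak g$ lying in $\mathfrak k$. Hence $p=\lambda_u$, and Lemma 1.2 gives (b). $\square$

## 5. Unitarily small $K$-types

Theorem 0.1 leaves the case $G(\lambda_u)=G$. A $K$-type of highest weight $\mu$ is *unitarily small* if $G(\lambda_u(\mu))=G$.

In this section positive systems are taken in $\Delta(\mathfrak g,\mathfrak t^c)$ and are required to contain $\Delta^+(\mathfrak k,\mathfrak t^c)$. For such a system, write $\xi_i$ for the fundamental weights and $2\rho_n=2\rho-2\rho_c$ for the sum of the positive weights of $\mathfrak p$. Let $V_s\subset V$ be the span of $\Delta(\mathfrak g,\mathfrak t^c)$, and write $\mu=\mu_z+m$ with $\mu_z$ central and $m\in V_s$.

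THEOREM 5.1 ([10, Th. 6.7]). *For a highest weight $\mu$ of a $K$-type, the following are equivalent.*

a) *The $K$-type is unitarily small.*

b) *$\lambda_u(\mu)=\mu_z$.*

c) *$\lambda_a(\mu)\in\mu_z+\operatorname{conv}(W\rho)$.*

d) *$\langle\xi_i,\mu\rangle\le\langle\xi_i,2\rho_n\rangle$ for all $i$, for a given positive system making $\mu+2\rho_c$ dominant.*

e) *The same inequalities hold for every positive system.*

f) *For some positive system, $m=\sum_{\beta\in\Delta^+(\mathfrak p,\mathfrak t^c)}c_\beta\beta$ with $0\le c_\beta\le1$.*

g) *$m=\sum_{\beta\in\Delta(\mathfrak p,\mathfrak t^c)}b_\beta\beta$ with $0\le b_\beta\le1$.*

In (c) one may equally use $W(\mathfrak g,\mathfrak t^c)$, since both hulls have the same dominant elements in $V$.

*Proof.* The central component of $\lambda_u(\mu)$ is $\mu_z$, so (a) and (b) are equivalent. By (1.2) and Lemma 1.2, so are (b) and (c). By Lemma 1.1(c), (b) means $m\preceq2\rho_n$, which is (d). Clearly (f) implies (g), and pairing (g) with $\xi_i$ gives (d). If (d) holds and a second positive system is the transform of the first by $w$, then

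$$
\langle w\xi_i,\mu+2\rho_c\rangle\le\langle\xi_i,\mu+2\rho_c\rangle\le\langle\xi_i,2\rho\rangle=\langle w\xi_i,2w\rho\rangle .
$$

Subtracting $\langle w\xi_i,2\rho_c\rangle$ gives (e).

It remains to deduce (f) from (e). This is done in [10] by induction over Levi subgroups; we minimize a convex function instead. Let $\beta$ run over the $N$ elements of $\Delta(\mathfrak p,\mathfrak t^c)$. Every $K$-dominant $y\in V_s$ is dominant for some positive system, so (e) gives

$$
\langle m,y\rangle\le\sum_\beta\max(\langle\beta,y\rangle,0)\qquad(y\ K\text{-dominant}). \tag{5.1}
$$

Put $\chi(s)=\int_0^s\min(1,\max(t,0))\,dt$. Then $\chi\ge0$ and $\chi(s)\ge\max(s,0)-\frac12$. For $\varepsilon>0$, let $y$ minimize on $V_s$ the function

$$
f(y)=\sum_\beta\chi(\langle\beta,y\rangle)-\langle m,y\rangle+\tfrac\varepsilon2|y|^2 .
$$

The first and last terms are $W(\mathfrak k,\mathfrak t^c)$-invariant and $m$ is $K$-dominant, so we may take $y$ to be $K$-dominant. By (5.1),

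$$
0=f(0)\ge f(y)\ge\tfrac12(\varepsilon|y|^2-N),
$$

so $|\varepsilon y|\le\sqrt{N\varepsilon}$. The gradient of $f$ vanishes at $y$:

$$
m-\varepsilon y=\sum_\beta\chi'(\langle\beta,y\rangle)\,\beta .
$$

These coefficients lie in $[0,1]$ and vanish unless $\langle\beta,y\rangle>0$. Thus $m-\varepsilon y$ has the form required in (f), for a positive system making $y$ dominant. The vectors having that form make up a finite union of compact sets. Letting $\varepsilon\to0$ proves (f). $\square$
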